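\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\pa}{\partial}
\newcommand{\CI}{C^\infty}
\newcommand{\ep}{\epsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\bA}{\mathbf A}
\newcommand{\Cl}{\operatorname{Cl}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\title{Boundary rigidity for algebraic Finsler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in dimension at least three, near a strictly convex boundary
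point, the boundary distance function determines a Finsler metric up to
isometry among the metrics whose slowness surfaces are algebraic of a given
degree. We assume a generic irreducibility condition, and that the norm is
known at one point. Without the last assumption there are generically at most
two solutions, and two can occur. Degree two is the Riemannian case. Under a
convex foliation condition we also obtain global lens rigidity.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a manifold with boundary, of dimension $n\geq3$, with a Finsler
metric $F$. All our Finsler metrics are smooth, strongly convex and
reversible. We ask whether the distances $d_F$ between boundary points near
$p\in\pa M$ determine $F$ near $p$. For general Finsler metrics they do not,
even up to isometry, because canonical transformations which move the fibers
of $T^*M$ can leave the data unchanged \cite{Iv,ES}. However, a Hamiltonian
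that comes from a differential equation is algebraic in the momentum. We show
that this property restores rigidity.

To state the result, let $\Sigma_x\subset T^*_xM$ be the {\em slowness
surface}, that is, the unit sphere of the dual norm. Grade the ring
$S=\CC[\xi_1,\ldots,\xi_n,u]$ by $\deg\xi_j=1$, $\deg u=2$; here $u$ plays the
role of the squared time frequency. By setting $u=1$ we identify the degree
$k$ part $S_k$ with the polynomials in $\xi$ of degree $\leq k$ which have the
parity of $k$. For even $d$, we call $F$ {\em algebraic of degree $d$} if
there are real polynomials $P(x,\cdot)\in S_d$, smooth in $x$, with
$$
P(x,0)=1,\qquad P=0\ \text{and}\ d_\xi P\neq0\ \text{on}\ \Sigma_x.
$$
We call $P\in S_d$ {\em admissible} if it is irreducible in $S$ and, for every
$\zeta\in\CC^n\setminus\{0\}$, the ideal $(P,\pa_\zeta P)\subset S$ is prime.
Here $\pa_\zeta=\sum\zeta_j\pa_{\xi_j}$, so the zero set of this ideal is a
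{\em polar variety} of $P$. Both notions are independent of coordinates.
Finally, $\pa M$ is {\em strictly convex} at $p$ if a boundary defining
function has negative second derivative at $p$ along every geodesic tangent to
$\pa M$ there. The distances between boundary points near $p$ are then the
lengths of short geodesics, so they depend only on the germ of $F$.

\begin{thm*}
Let $F$ and $\tilde F$ be algebraic of degree $d$, and let $\pa M$ be strictly
convex at $p$ for both. Suppose that $d_F=d_{\tilde F}$ on all pairs of
boundary points near $p$.
\begin{enumerate}
\item If $P(p,\cdot)$ is admissible and $F=\tilde F$ on $T_pM$, then there is
a diffeomorphism $\Phi$ between neighborhoods of $p$ in $M$, equal to the
identity on $\pa M$, such that $\Phi^*\tilde F=F$.
\item Let $d\geq6$, or $d=4$ and $n\geq4$. There is a proper algebraic subset
of $S_d$, depending only on the hyperplane $T_p\pa M$, with the following
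property. If $P(p,\cdot)$ lies outside this subset, then it is admissible, and
the germs at $p$ of all metrics $\tilde F$ as above, with no assumption on
$T_pM$, form at most two classes modulo such diffeomorphisms.
\end{enumerate}
\end{thm*}

\begin{rem*}
Metrics of degree $2$ are Riemannian. In this case $P=u-|\xi|^2$ is
admissible, and equality on $T_pM$ can be arranged by a change of coordinates
fixing the boundary. Thus (1) contains the local boundary rigidity theorem of
Stefanov, Uhlmann and Vasy \cite{SUV3}.

For larger $d$ the number of unknown functions is $\dim S_d-1$, which is
already $49$ for $n=3$, $d=6$. By polynomial approximation and (2), every
reversible, strongly convex norm is a $\CI$ limit of admissible algebraic
ones.

The number two in (2) is sharp. Let $F_0$ be an admissible norm of degree
$d\geq4$, and on $\{x_n\geq0\}$ put
$$
F=\frac{F_0(v',v_n)}{1+x_n},\qquad \tilde F=\frac{F_0(v',-v_n)}{1+x_n}.
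$$
The boundary is strictly convex for both, and $(x',x_n)\mapsto(-x',x_n)$ is an
isometry between them. For boundary points $a,b$, translation invariance and
reversibility give $d_{\tilde F}(a,b)=d_F(-a,-b)=d_F(b,a)=d_F(a,b)$. An
isometry fixing the boundary would give a reflection preserving $F_0$. In
suitable coordinates $\xi_n$ would then divide $\pa_{\xi_n}P$, which
admissibility forbids.
\end{rem*}

For the global problem, let $M$ be compact and connected. Suppose that
$\rho:M\to[0,\infty)$ is smooth, that $\rho^{-1}(0)=\pa M$, and that
$\rho^{-1}([T,\infty))$ has empty interior. Suppose also that for $t<T$ the
level set $\rho^{-1}(t)$ is regular, and strictly $F$-convex as the boundary
of $\{\rho\geq t\}$. This is the foliation condition of \cite{UV}. The {\em
lens data} assign to each inward unit vector at the boundary the exit time and
exit vector of its geodesic.

\begin{cor*}
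With $M$ and $\rho$ as above, let $F$ be non-trapping, algebraic of degree $d$
and admissible at every point. Let $\tilde F$ be algebraic of degree $d$,
equal to $F$ on $TM|_{\pa M}$, and such that $\pa M$ is strictly
$\tilde F$-convex. If $F$ and $\tilde F$ have the same lens data, then
$\Phi^*\tilde F=F$ for a diffeomorphism $\Phi$ of $M$ fixing $\pa M$.
\end{cor*}

Conjugate points are allowed here. For simple metrics the lens data can be
replaced by the boundary distance function.

The corollary follows from the theorem by layer stripping. Let $\gamma$ and
$\tilde\gamma$ be the unit speed geodesics of the two metrics with the same
initial vector at the boundary, and set
$\kappa(\dot\gamma(s))=\dot{\tilde\gamma}(s)$. The map $\kappa$ is defined on
all $F$-unit vectors over the interior, is smooth there, and conjugates the
flows. It extends by the identity to incoming and to outgoing boundary
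vectors. We claim that over $\{\rho<T\}$ it is the differential of a local
isometry $\Phi$.

Near $\pa M$ the lens data give equality of the local boundary distances, so
the theorem gives a local isometry. Its differential is the identity at the
boundary, and every geodesic starting close to $\pa M$ reaches $\pa M$ quickly
in at least one direction. Hence this differential equals $\kappa$.

Now suppose that the claim holds on $\{\rho<t\}$, with $0<t<T$, and let
$\rho(q)=t$. Choose a unit vector field $v(x)$ near $q$, and let $\Phi'(x)$ be
the base point of $\kappa(v(x))$. This smooth map equals $\Phi$ where
$\rho<t$, so it is a local diffeomorphism, and $\Phi'^*\tilde F=F$ where
$\rho\leq t$. A short chord of $\{\rho\geq t\}$ from $a$ to $b$ is taken by
$\kappa$ to a geodesic of the same length from $\Phi'(a)$ to $\Phi'(b)$. The
theorem therefore applies to $F$ and $\Phi'^*\tilde F$ on $\{\rho\geq t\}$,
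and extends $\Phi$ to an isometry near $q$. The extension is smooth, since the
map in the theorem is constructed from normal coordinates and the two metrics
agree to infinite order on $\rho^{-1}(t)$. Every geodesic starting close to
$q$ quickly enters $\{\rho<t\}$ in some direction, so again $\kappa=d\Phi$.
By compactness of the level sets the claim follows.

Since $\{\rho<T\}$ is dense, the base point of $\kappa(v)$ depends only on
that of $v$ everywhere, and $\Phi$ is a local isometry of $M$ to itself. It
fixes the boundary and maps the interior to the interior. Hence it is a
covering of degree one, which proves the corollary.

We recall the earlier work. The Riemannian boundary rigidity problem was posed
by Michel \cite{Mi}, and was solved for simple surfaces by Pestov and Uhlmann
\cite{PU}. For $n\geq3$, Uhlmann and Vasy \cite{UV} inverted the geodesic ray
transform near a convex boundary point. Their method was extended by Stefanov,
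Uhlmann and Vasy to the nonlinear problem in a conformal class \cite{SUV1}, to
tensors \cite{SUV2}, and to general Riemannian metrics \cite{SUV3}.

For Finsler metrics, Eptaminitakis and Stefanov \cite{ES} showed that lens
data determine the Hamiltonian exactly up to a canonical transformation. Our
theorem says that in the algebraic class this transformation can be taken to
come from the base manifold. The published rigidity results that we know
concern Randers metrics \cite{Mo}, a fixed conformal class \cite{LZ},
individual parameters of transversely isotropic media \cite{HUV}, or data from
interior sources \cite{HILS}. The idea that irreducibility makes a small piece
of a slowness surface informative was used for homogeneous elastic media in
\cite{HILV}. We need it for the polar varieties of the surface.

We do not prove Michel's conjecture for simple manifolds of dimension
$n\geq3$. The foliation hypothesis remains in the corollary, and simple
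manifolds need not satisfy it \cite{Am,La}. Also, for $d>2$ admissibility
excludes norms with a mirror symmetry, and we do not verify it here for the
determinantal polynomials of particular systems.

From \cite{UV} we take the artificial convex foliation, the exponential
weight, and the averaging over geodesics almost tangent to the leaves. We use
them in the semiclassical scaling introduced by Vasy \cite{Va}, where the
relevant slopes are of size $h^{1/2}$. For large $d$ this creates a
difficulty. A given frequency is seen only in an arc of directions of length
$h^{1/2}$, so the $j$th Taylor coefficient of the integrand along that arc
enters with the factor $h^{j/2}$. The higher coefficients are thus much
smaller than the usual errors of the symbol calculus.

We resolve this by dividing the Taylor series of the integrand by the
transport operator, at the level of operators and in the manner of the
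Weierstrass division theorem. This recovers any fixed number of Taylor
coefficients along a complex polar variety, with the loss of a power of $h$.
By admissibility, these coefficients determine the unknown modulo gauge. As in
\cite{SUV2}, we first treat the gauge by a weighted solenoidal decomposition,
and then pass to the normal gauge.

The loss of a power of $h$ turns out to be harmless. The difference of the
metrics vanishes to infinite order at the boundary, and its ray transform is
quadratically small, a fact used with interpolation in \cite{SU}. Together
these give a recursion in the parameter of the weight, which forces the
difference to vanish. In particular, we obtain a short proof of the Riemannian
theorem as well.

\section{Polar varieties}\label{sec:polar}

Let $P\in S_d$, with $P(0)=1$, define a norm $F$ with slowness surface
$\Sigma$. By the implicit function theorem, nearby real polynomials define
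nearby norms, which depend smoothly on the polynomial. Put
$\xi(v)=\pa_vF(v)\in\Sigma$. Then $\pa_\xi P(\xi(v))=\lambda(v)v$ with
$\lambda(v)\neq0$. Let $E=\{Q\in S_d:\ Q(0)=0\}$. Since
$F(v)=\max_{\xi\in\Sigma}\xi\cdot v$, the derivative of $F(v)$ with respect to
$P$ in the direction $Q\in E$ is
\begin{equation}\label{eq:W}
W(v)Q=-Q(\xi(v))/\lambda(v).
\end{equation}
The functions $\xi$, $\lambda$ and $W$ are real analytic for $v\neq0$, so they
make sense for nearby complex $v$.

\begin{lemma}\label{lem:polar}
Let $P$ be admissible, $v_0\in\RR^n\setminus\{0\}$ and
$\zeta\in\CC^n\setminus\{0\}$, with $\zeta\cdot v_0=0$. Let $Q\in S_k$, and
suppose that the restriction of $Q(\xi(v))$ to the complex hyperplane
$\zeta\cdot v=0$ vanishes to infinite order at $v_0$. Then
$Q\in(P,\pa_\zeta P)$. If $Q\in E$, then $Q=(\theta\cdot\xi)\,\pa_\zeta P$ for
some $\theta\in\CC^n$.
\end{lemma}

\begin{proof}
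By strong convexity, $v\mapsto\xi(v)$ induces a biholomorphism from a
neighborhood of $[v_0]$ in $\PP^{n-1}$ onto a neighborhood of $\xi(v_0)$ in the
complex hypersurface $\{P=0\}$. Moreover
$\pa_\zeta P(\xi(v))=\lambda(v)\,\zeta\cdot v$. So $Q$ vanishes on a non-empty
open subset of $\{P=\pa_\zeta P=0,\ u=1\}$. By homogeneity it vanishes on a
non-empty open subset of the zero set of the prime ideal $(P,\pa_\zeta P)$,
and hence belongs to this ideal. In degree $d$ this means
$Q=cP+(\theta\cdot\xi)\pa_\zeta P$, and $c=Q(0)$.
\end{proof}

The polynomials in the last statement are the symbols of changes of
coordinates. Indeed, let $P$ depend on $x$, and for a vector field $U$ put
\begin{equation}\label{eq:D}
\cD U=\pa_\xi P\cdot\pa_x(U\cdot\xi)-\pa_xP\cdot U.
\end{equation}
This is a first order differential operator with values in $E$. If we replace
$\pa_x$ by $\zeta$ in its leading part, we get the map
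$\sigma(x,\zeta)\theta=(\theta\cdot\xi)\pa_\zeta P$. This map is injective for
complex $\zeta\neq0$, because the normals of $\Sigma_x$ span $\RR^n$. On
$\Sigma$ the Hamilton field of $P$ is $\lambda$ times the geodesic vector
field. So along any geodesic $\gamma$, in any parametrization,
\begin{equation}\label{eq:potential}
W(\gamma,\dot\gamma)\,\cD U(\gamma)
=-\frac{d}{dt}\big(U(\gamma)\cdot\xi(\gamma,\dot\gamma)\big).
\end{equation}

The rest of this section is needed only for part (2) of the theorem.

\begin{prop}\label{prop:generic}
If $d\geq6$, or $d=4$ and $n\geq4$, then the admissible polynomials contain a
non-empty Zariski open subset of $S_d$.
\end{prop}

\begin{proof}
Let $\PP=\operatorname{Proj}S$, the weighted projective space
$\PP(1,\ldots,1,2)$. Its only singular point is $\{\xi=0\}$, which
$X=\{P=0\}$ avoids when $P(0)\neq0$. Consider the open set of irreducible $P$
with $P(0)\neq0$ and $\pa_\zeta P\neq0$ for all $\zeta\neq0$. Over it, the
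complete intersections $\{P=\pa_\zeta P=0\}$ form a proper flat family
parametrized by $(P,[\zeta])$. Such a scheme is integral exactly when its
ideal is prime, as the ideal is unmixed. Integrality of the fibers is an open
condition \cite[Th\'eor\`eme~12.2.4]{EGA}, and $\PP^{n-1}$ is proper. So it
suffices to find one admissible $P$ in this set.

We use the following theorems of Ravindra and Srinivas \cite{RS1,RS2}. Let $V$
be a normal complex projective variety and $L$ a very ample line bundle on it.
For very general $X\in|L|$, the restriction $\Cl(V)\to\Cl(X)$ of divisor class
groups is an isomorphism if $\dim V\geq4$, and also if $\dim V=3$ and
$K_V\otimes L$ is globally generated. We take $V=\PP$ and $L=\cO(d)$. For
$n=3$ we have $K_V\otimes L=\cO(d-5)$, which is globally generated for
$d\geq6$. Thus for very general $P$ the variety $X$ is smooth, and $\Cl(X)$ is
generated by $\cO(1)$.

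Since $H^1(\PP,\cO(j))=0$ for all $j$, every section of $\cO_X(k)$ comes from
$S_k$. So if the divisor of $\pa_\zeta P$ on $X$ is not prime, then
$\pa_\zeta P\equiv Q_1Q_2$ modulo $P$, with $Q_1,Q_2$ of positive degree. As
the degree is less than $d$, this is an equality in $S$. Setting $u=0$, we see
that $\pa_\zeta P|_{u=0}$ is a reducible or zero form of degree $d-1$ in $n$
variables.

The largest family of such forms consists of those with a linear factor. Its
codimension is $\binom{n+d-3}{d-1}-n+1$, which is at least $n$ under our
assumptions. For each $\zeta$, the linear map $P\mapsto\pa_\zeta P|_{u=0}$ is
onto the forms of degree $d-1$, and $[\zeta]$ has only $n-1$ parameters. Hence
for general $P$ no $\pa_\zeta P|_{u=0}$ is reducible or zero.
\end{proof}

Next we recover a norm from its restriction to the hyperplane $v_n=0$. This is
a version of the classical recovery of a surface from the branch curve of a
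projection, which goes back to Segre \cite{Se}. Write $\xi=(\xi',\xi_n)$ and
$\pa_n=\pa_{\xi_n}$, and let $\Delta\in\CC[\xi',u]$ be the discriminant of $P$
with respect to $\xi_n$. Consider the condition
\begin{equation}\label{eq:general}
\pa_n^dP\neq0,\qquad \Delta\ \text{is irreducible},\qquad
\cR=S/(P,\pa_nP)\ \text{is normal}.
\end{equation}

A general admissible $P$ satisfies it. Indeed, at a point with $\xi'\neq0$ the
coefficients of $P(\xi',\cdot,u)$ can be prescribed arbitrarily. At a point
with $\xi'=0$ and $\xi_nu\neq0$, the values of $P$ and $\pa_nP$ can be
prescribed. The remaining points, other than the origin, are not zeros of a
general $P$. By Bertini's theorem, the cone $\{P=\pa_nP=0\}$ is then smooth
away from the origin. It is a complete intersection of dimension $n-1\geq2$,
so it is normal. Likewise $\Delta$ has no repeated factor, since this is true
of the universal discriminant and $\{\xi'=0\}$ has codimension at least two.
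The zero set of $\Delta$ is the image of the cone, and so is irreducible.

\begin{prop}\label{prop:shadow}
Let $d\geq4$, and let $P$ be admissible and satisfy \eqref{eq:general}. If an
algebraic norm $\tilde F$ of degree $d$ equals $F$ on $\{v_n=0\}$, then
$\tilde F=F\circ L$ for an invertible linear map $L$ which is the identity on
this hyperplane.
\end{prop}

\begin{proof}
The surfaces $\Sigma$ and $\tilde\Sigma$ have the same projection to the
$\xi'$ space. Its boundary $\Sigma'$ is Zariski dense in $\{\Delta=0\}$. Over
$\Sigma'$ lie graphs $\xi_n=z(\xi')$ in $\Sigma$ and $\xi_n=\tilde z(\xi')$ in
$\tilde\Sigma$, on which the respective polynomials have a multiple root in
$\xi_n$.

Take the irreducible factor of $\tilde P$ that vanishes on $\tilde\Sigma$. Let
it have degree $d_1\leq d$, and degree $k\leq d_1$ in $\xi_n$. Its
discriminant is non-zero, has degree $(k-1)(2d_1-k)$, and is divisible by
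$\Delta$, which has degree $d(d-1)$. Hence $k=d_1=d$. So $\tilde P$ is
irreducible, is monic in $\xi_n$ up to a constant, and has discriminant
proportional to $\Delta$.

As $\Delta$ has no repeated factor, over a general point of $\{\Delta=0\}$
each of $P,\tilde P$ has just one multiple root. So $z$ and $\tilde z$ lie in
the fraction field of $\CC[\xi',u]/(\Delta)$, which is therefore also the
fraction field of $\cR$. Now $\tilde z$ is integral and homogeneous of degree
one. By normality $\tilde z=\alpha z+\beta\cdot\xi'$. The coefficients are
real, since by Lemma~\ref{lem:polar} no non-zero linear form vanishes on the
graph of $z$.

If $\alpha=0$, then $\tilde P(\xi',\beta\cdot\xi',u)$ is divisible by
$\Delta$ and has smaller degree, so it is zero. This contradicts
irreducibility. Hence $\alpha\neq0$. Put
$\hat P(\xi)=\tilde P(\xi',\alpha\xi_n+\beta\cdot\xi')$. Both $\hat P$ and
$\pa_n\hat P$ vanish on the graph of $z$, so Lemma~\ref{lem:polar} gives
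$$
\hat P=P+(\theta\cdot\xi)\pa_nP,\qquad \pa_n\hat P=c\,\pa_nP.
$$
Thus $(\theta\cdot\xi)\pa_n^2P$ is a constant multiple of $\pa_nP$. The latter
is irreducible, since the ideal is prime, and has degree at least $3$.
Therefore $\theta=0$ and $\hat P=P$. The two slowness surfaces now meet, and
are components of the same smooth real locus, so they coincide. Dualizing,
$\tilde F(v)=F(v'+\beta v_n,\alpha v_n)$.
\end{proof}

\section{Semiclassical calculus}\label{sec:calc}

Let $h>0$ be small and $\ep=h^{1/2}$. In this section and the next we split
the variables as $x=(x_1,x')$ and $\xi=(\xi_1,\xi')$, and put
$$
\Xi=(\Xi_1,\Xi')=(\ep\xi_1,h\xi').
$$
We write $\Psi^m$ for the operators which, in the variables $(x_1,x'/\ep)$,
are semiclassical pseudodifferential operators of order $m$ with small
parameter $\ep$. This class contains $a(x,\ep D_1,hD')$ whenever
$$
|\pa_x^\alpha\pa_\Xi^\beta a|\leq C_{\alpha\beta}\langle\Xi\rangle^{m-|\beta|}
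$$
uniformly in $h$. We use the standard calculus, for which see
\cite[Appendix~E]{DZ}. Thus $\Psi^m\Psi^{m'}\subset\Psi^{m+m'}$, and the
symbol of a product has a local asymptotic expansion, equal to the product of
the symbols modulo $\ep\Psi^{m+m'-1}$. Elements of $\Psi^m$ are uniformly
bounded between the Sobolev spaces defined by powers of $\langle\Xi\rangle$.
The norms of these spaces differ from the ordinary Sobolev norms by at most a
power of $h$. Below, $H^s$ always denotes the ordinary space.

We work microlocally on sets of the form
\begin{equation}\label{eq:cone}
\cU=B\times\{|\Xi_1|<4\langle\Xi'\rangle\},
\end{equation}
where $B$ is a ball. An identity between operators {\em holds on $\cU$} if the
full symbol of the difference is $O(h^\infty\langle\Xi\rangle^{-\infty})$,
with all derivatives, for $x$ in compact subsets of $B$ and
$|\Xi_1|\leq L\langle\Xi'\rangle$, for every $L<4$. Such identities can be
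composed, and the symbols in them need only be defined on $\cU$. A matrix
valued operator of order $0$ whose symbol is uniformly injective on $\cU$ has
a left inverse on $\cU$. In particular this applies to elements of
$1+\ep\Psi^0$. On $\cU$ we have
$\langle\Xi\rangle\asymp\langle\Xi'\rangle$, so symbols in $\Xi'$ alone are
symbols in $\Xi$ there.

The following form of a computation in \cite{UV} supplies our symbols.

\begin{lemma}\label{lem:symbol}
If $b$ is a Schwartz function on $\RR\times\RR^{n-1}$, then
$$
a(\Xi)=\iint e^{iT(\Xi_1+Y\cdot\Xi')}b(T,Y)\,dT\,dY
$$
is a classical symbol of order $-1$, depending continuously on $b$. Its
leading term is $2\pi\int\delta(\Xi_1+Y\cdot\Xi')b(0,Y)\,dY$.
\end{lemma}

\begin{proof}
Up to a reflection, $a$ is the Fourier transform of $|T|^{1-n}b(T,X/T)$. In
polar coordinates $(T,X)=s\theta$ this function is
$$
s^{1-n}\,|\theta_1|^{1-n}b(s\theta_1,\theta'/\theta_1).
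$$
The factor multiplying $s^{1-n}$ is smooth on $[0,\infty)\times\sphere^{n-1}$,
being flat at $\theta_1=0$, and it decays rapidly with all derivatives as
$s\to\infty$. Its Taylor series at $s=0$ gives the expansion of $a$. The first
term is obtained by replacing $b(T,Y)$ with $b(0,Y)$.
\end{proof}

We also need to divide polynomials by a linear form. Let $\cP_N$ be the space
of polynomials of degree $\leq N$ on $\CC^{n-1}$. For
$Z\in\CC^{n-1}\setminus\{0\}$ define $\Pi$ and $R$ on $\cP_N$ by
\begin{equation}\label{eq:division}
\Pi G(w)=G\big(w-(w\cdot Z)\bar Z/|Z|^2\big),\qquad G=\Pi G+(w\cdot Z)RG.
\end{equation}
Here $w\cdot Z$ is the bilinear product. Then $\Pi$ is a projection which
commutes with dilations of $w$, and its kernel consists of the polynomials
vanishing on $\{w\cdot Z=0\}$. We shall take
$$
Z=i\Xi'+e_n,
$$
where $e_n$ is the last basis vector. As $|Z|=\langle\Xi'\rangle$, the maps
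$\Pi$ and $R$ are then Fourier multipliers of orders $0$ and $-1$ on $\cU$.

\section{Proofs}

We first prove part (1) of the theorem. For each of the two metrics introduce
boundary normal coordinates $(y,\varrho)$ centered at $p$. Thus $\varrho$ is
the distance to the boundary, and $y$ is constant along the normal geodesics.
Identify the two neighborhoods of $p$ by these coordinates. This
identification will be the map $\Phi$, and we must show that $\tilde P=P$ near
$p$.

The differential of $\Phi$ at $p$ is the identity, so the norms still agree at
$p$. Since $P(p,\cdot)$ is irreducible, $\tilde P=P$ at $p$. Put
$\nu=d\varrho$. Both polynomials satisfy
\begin{equation}\label{eq:normal}
P(x,\nu)=0,\qquad \pa_{\xi_\alpha}P(x,\nu)=0\quad(\alpha<n),
\end{equation}
while $\pa_{\xi_n}P(x,\nu)\neq0$. Hence $f=\tilde P-P$ takes values in
$$
E_0=\{Q\in E:\ Q(\nu)=0,\ \pa_{\xi_\alpha}Q(\nu)=0\ \text{for}\ \alpha<n\}.
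$$
Coefficients of polynomials will always refer to these coordinates.

The next lemma is proved by the sign argument of \cite{LSU}.

\begin{lemma}\label{lem:flat}
Near $p$, the function $f$ vanishes to infinite order at $\pa M$.
\end{lemma}

\begin{proof}
Suppose that $Q\in E_0$ and $W(p,v)Q=0$ for all $v$ tangent to $\pa M$. By
Lemma~\ref{lem:polar}, $Q=(\theta\cdot\xi)\pa_{\xi_n}P$. The condition
$Q(\nu)=0$ gives $\theta_n=0$, and then $\pa_{\xi_\alpha}Q(\nu)=0$ gives
$\theta_\alpha=0$. So the map sending a polynomial in $P(p,\cdot)+E_0$ to the
restriction of its norm to $\{v_n=0\}$ has injective differential at
$P(p,\cdot)$. It is therefore injective, with injective differential, on a
neighborhood. The boundary distances determine the norms on $T\pa M$, so
$f=0$ on $\pa M$ near $p$.

Suppose next that $f=\varrho^kQ(y)+O(\varrho^{k+1})$ with $k\geq1$ and
$Q(y_0)\neq0$. Then $W(y_0,v_0)Q(y_0)\neq0$ for some tangential $v_0$. So
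$\tilde F-F$ has a strict sign at interior points near $y_0$, in directions
near $v_0$. By strict convexity, short chords of either metric near
$(y_0,v_0)$ lie in the interior except for their endpoints. If the sign is
negative, such an $F$-chord shows that $d_{\tilde F}<d_F$ at its endpoints. If
it is positive, an $\tilde F$-chord shows the opposite inequality. Both are
impossible.
\end{proof}

Extend $P$ smoothly to $\varrho<0$, preserving \eqref{eq:normal} and
$P(x,0)=1$. Extend $f$ by zero. This gives smooth extensions of both metrics
to a neighborhood of $p$.

\begin{lemma}\label{lem:quadratic}
If $\gamma$ is a short $F$-geodesic joining boundary points near $p$, then
$$
\Big|\int W(\gamma,\dot\gamma)f(\gamma)\,dt\Big|
\leq C\sup_\gamma\,(|f|+|df|)^2.
$$
\end{lemma}

\begin{proof}
Let $\mu=\sup_\gamma(|f|+|df|)$, let $\ell$ be the length of $\gamma$, and let
$\tilde\gamma$ be the short $\tilde F$-geodesic with the same endpoints.
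Parametrize both on $[0,1]$ with constant speed. The geodesic equations are
homogeneous of degree two in the velocity, and along $\gamma$ their right hand
sides differ by $O(\ell^2\mu)$. Hence $D=\tilde\gamma-\gamma$ satisfies
$$
|\ddot D|\leq C(\ell^2|D|+\ell|\dot D|+\ell^2\mu),\qquad D(0)=D(1)=0.
$$
For small $\ell$ this gives $|D|+|\dot D|\leq C\ell^2\mu$. Since
$\tilde\gamma$ is a critical point of the $\tilde F$-length, the
$\tilde F$-lengths of $\gamma$ and $\tilde\gamma$ differ by $O(\mu^2)$. The
length of $\tilde\gamma$ is $\ell$ by assumption. By \eqref{eq:W}, the
$\tilde F$-length of $\gamma$ is $\ell+\int Wf\,dt+O(\mu^2)$.
\end{proof}

We now set up the linear problem. As in \cite{UV}, we bend the level sets
slightly: put $x_n=\varrho+\delta|y|^2$, and use the coordinates $x=(y,x_n)$.
For small $\delta>0$, the function $x_n$ still has negative second derivative
along the geodesics tangent to $\pa M$ at $p$.

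Given $\omega\in\sphere^{n-2}$, rotate the $y$ coordinates so that
$\omega=e_1$, and write $x=(x_1,x')$. All constants below are uniform in
$\omega$. Parametrize the geodesics with direction near $\omega$ by $x_1$.
Their velocities are then $(1,w)$, with $w\in\RR^{n-1}$, and they satisfy
$$
\dot w=\Gamma(x,w),\qquad \Gamma_n(0,0)<0.
$$
We write $W(x,w)$ for $W(x,(1,w))$. Let $\gamma_{x,w}(t)$ be the geodesic with
position $x$ and slope $w$ at $t=0$, and let $w(t)$ be its slope at time $t$.
Let $B_r$ be the coordinate ball of radius $r$. For small $r$ and $|w|$, and
for $x\in B_{4r}$, this geodesic is defined for $|t|\leq7r$, and
$\Gamma_n\leq-c<0$ along it. Its last coordinate therefore satisfies
\begin{equation}\label{eq:concave}
\gamma_n(t)-x_n\leq|w||t|-ct^2/2.
\end{equation}

Fix $\psi\in\CI_c(B_{4r})$ equal to $1$ on $B_{3r}$, and
$\chi_0\in\CI_c((-7r,7r))$ equal to $1$ on $[-6r,6r]$. For
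$\chi\in\CI_c(\RR^{n-1})$ and a function $G(x,w)$ define
\begin{equation}\label{eq:A}
A_\chi G(x)=\frac{\psi(x)}{\ep}\iint\chi(V)\chi_0(t)\,
e^{(\gamma_n(t)-x_n)/h}G(\gamma(t),w(t))\,dt\,dV,
\end{equation}
where $\gamma=\gamma_{x,\ep V}$. If $G$ is supported in $x\in B_{2r}$, then
$\chi_0$ can be omitted. In that case $A_\chi G$ is $e^{-x_n/h}$ times an
average of the ray transform of $e^{x_n/h}G$. From now on $\cU$ is the set
\eqref{eq:cone} with $B=B_{3r}$.

\begin{lemma}\label{lem:A}
If $q(x,w)$ is smooth, then $g\mapsto A_\chi(w^\alpha qg)$ belongs to
$\ep^{|\alpha|}\Psi^{-1}$. If $G$ is a polynomial, then on $B_{3r}$ the symbol
of $g\mapsto A_\chi(G(w/\ep)g)$ is, modulo $\ep$ times a symbol of order $-1$,
$$
a_\chi G=\iint\chi(V)\,e^{iT\Xi_1+(TV+T^2\Gamma_0/2)\cdot Z}\,
G(V+T\Gamma_0)\,dT\,dV,\qquad\Gamma_0=\Gamma(x,0).
$$
For each $N$ there are finitely many $\chi_k$ such that the map
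$$
\cP_N\ni G\mapsto\big((\langle\Xi\rangle a_{\chi_k}G)_k,\ (1-\Pi)G\big)
$$
is uniformly injective on $\cU$.
\end{lemma}

\begin{proof}
Put $t=\ep T$. By Taylor's formula there are smooth functions
$\Gamma^{(1)},\Gamma^{(2)}$ of $(x,\ep V,\ep T)$ such that
$$
w(t)=\ep(V+T\Gamma^{(1)}),\qquad\gamma(t)-x=(\ep T,hTY),\qquad
Y=V+T\Gamma^{(2)}.
$$
At $\ep=0$ they equal $\Gamma_0$ and $\Gamma_0/2$. Since
$\pa_VY=1+O(r)$, we may use $Y$ in place of $V$ as the variable of
integration. The symbol then has the form in Lemma~\ref{lem:symbol}. On the
support of its amplitude $|Y|\leq C(1+|T|)$, and by \eqref{eq:concave} the
exponential factor satisfies $e^{TY_n}\leq e^{C|T|-cT^2/2}$. So the amplitude
is Schwartz in $(T,Y)$, and smooth in $(x,\ep)$ down to $\ep=0$. This proves
the first two statements.

The function $\langle\Xi\rangle a_\chi$ extends continuously to the radial
compactification in $\Xi$, and $\Pi$ extends continuously to the closure of
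$\cU$ there. By compactness, it suffices to show at each point of this closure
that if $G=\Pi G$ is annihilated for all $\chi$, then $G=0$. The part of $G$
of highest degree is also in the range of $\Pi$. So it is enough to show that
this part vanishes on $\{V\cdot Z=0\}$.

At a finite point put $\mu=-\Gamma_0\cdot Z$, whose real part is positive, and
$T_*=(i\Xi_1+V\cdot Z)/\mu$. The integral in $T$ is Gaussian, and equals
$$
(2\pi/\mu)^{1/2}e^{\mu T_*^2/2}\,\hat G(V+T_*\Gamma_0),\qquad
\hat G=\exp\big((\Gamma_0\cdot\pa_V)^2/2\mu\big)G.
$$
It vanishes for all real $V$, and hence for all complex $V$. The map
$V\mapsto V+T_*\Gamma_0$ is a projection onto the complex hyperplane
$\{i\Xi_1+V\cdot Z=0\}$. So $\hat G$ vanishes on this hyperplane, and its part
of highest degree vanishes on $\{V\cdot Z=0\}$. That part is the same for
$\hat G$ and $G$.

At an infinite point we have $\Xi'\neq0$, and $Z/|Z|$ becomes
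$i\Xi'/|\Xi'|$. By Lemma~\ref{lem:symbol}, $G$ vanishes on the real hyperplane
$\{\Xi_1+V\cdot\Xi'=0\}$, and the same conclusion follows.
\end{proof}

Let $\cD_h=he^{-x_n/h}\cD e^{x_n/h}$. Its semiclassical symbol is
$\sigma(x,ih\xi+dx_n)$. Take adjoints with respect to $dx$ and fixed Hermitian
inner products. The following estimate is the main step.

\begin{prop}\label{prop:main}
For small $r$ there are finitely many $\chi_k$ and constants $C,K$ such that,
for small $h$ and all $g\in\CI_c(B_{2r};E)$,
$$
\|g\|_{H^2}\leq Ch^{-K}\Big(\sup_{\omega,k}\|A_{\chi_k}(Wg)\|_{H^3}
+\|\cD_h^*g\|_{H^1}\Big).
$$
\end{prop}

\begin{proof}
We begin by choosing $N$. Let $G_0(x):E\to\cP_N$ be the Taylor polynomial of
degree $N$ of $W(x,w)$ at $w=0$. Let $Z\in\CC^{n-1}\setminus\{0\}$ and
$\zeta=(0,Z)$, so that $\zeta\cdot e_1=0$. If $\Pi G_0(0)Q=0$ for every $N$,
then Lemma~\ref{lem:polar} shows that $Q$ is in the range of
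$\sigma(0,\zeta)$. Thus
\begin{equation}\label{eq:injective}
Q\mapsto\big(\Pi G_0(x)Q,\ |Z|^{-1}\sigma(x,\zeta)^*Q\big)
\end{equation}
is injective at $x=0$ for large $N$. Injectivity is an open condition, and it
persists when $N$ increases. By compactness one $N$ works for all $\omega$ and
$Z/|Z|$, and for all $x\in B_{4r}$ once $r$ is small. Fix this $N$ and the
$\chi_k$ given by Lemma~\ref{lem:A}, and write $\bA=(A_{\chi_k})_k$.

For the moment fix $\omega$ as well. The identities between operators below
hold on $\cU$. We regard a polynomial in $w$ whose coefficients are operators
as an operator which maps $g(x)$ to a function of $(x,w)$.

The geodesic vector field, conjugated by $e^{x_n/h}$ and multiplied by $h$, is
$$
\cX=h\pa_1+w\cdot(h\pa_{x'}+e_n)+h\Gamma\cdot\pa_w=w\cdot Z+\ep\cX',\qquad
\cX'=i\Xi_1+\ep\Gamma\cdot\pa_w.
$$
In \eqref{eq:A} it produces a total derivative in $t$. After an integration by
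parts only a term with $\chi_0'$ is left, and on its support the exponential
is $O(e^{-c'/h})$ with $c'>0$. So $\bA\cX$, acting on polynomials in $w$, is
in $h^\infty\Psi^{-1}$.

Define $G_{j+1}$ to be the Taylor polynomial in $w$, of degree $N$, of
$-\cX'RG_j$. Since $R$ has order $-1$, all the $G_j$ have order $0$. By
\eqref{eq:division},
$$
G_j=\Pi G_j+\cX RG_j-\ep\cX'RG_j.
$$
Apply $\bA$. By Lemma~\ref{lem:A}, Taylor remainders of order $N+1$ contribute
elements of $\ep^{N+1}\Psi^{-1}$. Modulo this space we therefore have
$\bA W=\bA G_0$ and $\bA G_j=\bA\Pi G_j+\ep\bA G_{j+1}$. Iterating gives
\begin{equation}\label{eq:divided}
\bA W-\bA\Pi G\in\ep^{N+1}\Psi^{-1},\qquad
G=\sum_{j=0}^N\ep^jG_j\in G_0+\ep\Psi^0.
\end{equation}

Let $\Lambda$ be the substitution $w=\ep V$ on $\cP_N$. It commutes with
$\Pi$, and $\|\Lambda^{-1}\|\leq\ep^{-N}$. By the last part of
Lemma~\ref{lem:A}, there are $B\in\Psi^1$ and $B'\in\Psi^0$ with
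$B\bA\Lambda^{-1}+B'(1-\Pi)=1$. Apply this to $\Lambda\Pi G$, which is
annihilated by $1-\Pi$. With \eqref{eq:divided} we get
$\Lambda\Pi G-B\bA W\in\ep^{N+1}\Psi^0$. Multiplying by $\Lambda^{-1}$,
$$
\Pi G_0-\Lambda^{-1}B\,\bA W\in\ep\Psi^0.
$$
The point is that the error is still small, although a factor $\ep^{-N}$ has
been lost.

On $\cU$, the symbol of $\cD_h$ is
$\sigma(x,(0,Z))+O(\ep\langle\Xi\rangle)$. So by \eqref{eq:injective} the pair
$(\Pi G_0,\langle\Xi\rangle^{-1}\cD_h^*)$ has a left inverse of order $0$.
Inserting the previous formula and inverting an element of $1+\ep\Psi^0$, we
obtain
$$
1=\ep^{-N}B_1\bA W+B_2\cD_h^*\quad\text{on }\cU,\qquad
B_1\in\Psi^1,\ B_2\in\Psi^{-1}.
$$
Let $\vartheta_\omega(\Xi)$ be a symbol of order $0$, equal to $1$ for
$|\Xi_1|\leq\langle\Xi'\rangle$ and to $0$ for
$|\Xi_1|\geq2\langle\Xi'\rangle$. Since $g$ is supported in $B_{2r}$, it
follows that
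$$
\|\vartheta_\omega g\|_{H^2}\leq Ch^{-K}\big(\|\bA(Wg)\|_{H^3}
+\|\cD_h^*g\|_{H^1}\big)+O(h^\infty)\|g\|_{L^2}.
$$

Finally we vary $\omega$. Let $\eta$ be the part of $\xi$ dual to $y$. Because
$n\geq3$, some $\omega_0\in\sphere^{n-2}$ is orthogonal to $\eta$. If
$|\omega-\omega_0|\leq\ep/2$, then
$|\Xi_1|=\ep|\omega\cdot\eta|\leq h|\eta|/2\leq\langle\Xi'\rangle$, so
$\vartheta_\omega=1$ at $\xi$. Thus $O(\ep^{2-n})$ directions $\omega$ cover
all frequencies. Summing over them, increasing $K$ and absorbing the last term
proves the proposition.
\end{proof}

\begin{prop}\label{prop:gauge}
With a larger $K$, for small $h$ and all $g\in\CI_c(B_r;E_0)$,
$$
\|g\|_{L^2}\leq Ch^{-K}\sup_{\omega,k}\|A_{\chi_k}(Wg)\|_{H^3}.
$$
\end{prop}

\begin{proof}
The symbol of $\cD_h$ is injective for all real $\xi$, since
$ih\xi+dx_n\neq0$. So $\cD_h^*\cD_h$ is elliptic in the ordinary semiclassical
calculus with parameter $h$. Apply a parametrix for it to $\cD_h^*g$, and
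multiply the result by a cutoff supported in $B_{2r}$ and equal to $1$ near
$\overline{B_r}$. This gives $U\in\CI_c(B_{2r};\CC^n)$ such that
$$
g^s=g-\cD_hU\quad\text{satisfies}\quad
\|\cD_h^*g^s\|_{H^1}=O(h^\infty)\|g\|_{L^2}.
$$
By \eqref{eq:potential}, $A_\chi(Wg^s)=A_\chi(Wg)$. In view of
Proposition~\ref{prop:main}, it suffices to show that
$\|g\|_{L^2}\leq C\|g^s\|_{H^2}$.

We use the coordinates $(y,\varrho)$, writing $\pa_j$ for the coordinate
derivatives. From \eqref{eq:D} and \eqref{eq:normal},
$$
(\cD U)(\nu)=P_{\xi_n}\pa_\varrho U^n,\qquad
\pa_{\xi_\alpha}(\cD U)(\nu)=P_{\xi_n}\pa_\varrho U^\alpha
+\sum_jP_{\xi_\alpha\xi_j}\pa_jU^n,
$$
where the derivatives of $P$ are evaluated at $\nu$ and $P_{\xi_n}\neq0$.
Passing from $\cD$ to $\cD_h$ replaces $\pa_\varrho$ by $h\pa_\varrho+1$,
which does not decrease any Sobolev norm. Since $g$ has values in $E_0$, the
functionals defining $E_0$ take the same values on $\cD_hU$ and on $-g^s$. The
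first equation gives $\|U^n\|_{H^2}\leq C\|g^s\|_{H^2}$, and then the second
gives $\|U^\alpha\|_{H^1}\leq C\|g^s\|_{H^2}$. Hence
$\|g\|_{L^2}\leq\|g^s\|_{L^2}+C\|U\|_{H^1}\leq C\|g^s\|_{H^2}$.
\end{proof}

We can now finish the proof of (1). Choose $c_0>0$ so small that
$\{\varrho\geq0,\ x_n\leq2c_0\}\subset B_r$. Multiply $f$ by a function of
$x_n$ which is $1$ for $x_n\leq c_0$ and $0$ for $x_n\geq2c_0$. We keep the
name $f$ for the product, which lies in $\CI_c(B_r;E_0)$. Put
$$
m(t)=\|f\|_{L^2(\{x_n\leq t\})},\qquad
\Theta(\tau)=\sup_te^{-\tau t}m(t).
$$
It suffices to show that $m(t)=0$ for some $t>0$, so we may assume
$m(c_0)>0$. Since $\varrho\leq x_n$, Lemma~\ref{lem:flat} shows that $m(t)=0$
for $t\leq0$ and $m(t)=O(t^\infty)$. Consequently
\begin{equation}\label{eq:decay}
\Theta(\tau)=O(\tau^{-\infty})\quad\text{as }\tau\to\infty.
\end{equation}

We use the interpolation inequality in the following form. Consider functions
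supported in a fixed ball, with fixed bounds on all their derivatives. On any
half-space $\{x_n\leq t\}$, the $C^j$ norm of such a function is at most
$C_{j,\theta}$ times the power $\theta$ of its $L^2$ norm. This holds for
every $\theta<1$, uniformly in $t$.

In particular $|f|+|df|\leq Cm(t)^{9/10}$ on $\{x_n\leq t\}$. Let $\gamma$ be
one of the geodesic segments in \eqref{eq:A}, and suppose that it lies in
$\{x_n\leq t\}$. Its endpoints are outside $B_{2r}$. So if $t\leq c_0$, its
part in $\{\varrho>0\}$ is a short chord, and Lemma~\ref{lem:quadratic} gives
$$
\Big|\int_\gamma Wf\Big|\leq Cm(t)^{9/5}.
$$
For $t>c_0$ the same bound is trivial.

Let $\tau=1/h$ and $g=e^{-\tau x_n}f$. Then
$A_{\chi_k}(Wg)=\ep^{-1}e^{-\tau x_n}J$, where
$$
J(x)=\psi(x)\int\chi_k(V)\Big(\int_{\gamma_{x,\ep V}}Wf\Big)\,dV.
$$
All derivatives of $J$ are bounded uniformly in $h$ and $\omega$. By
\eqref{eq:concave}, the geodesics occurring in $J(x)$ do not go deeper than
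$x_n+Ch$. Hence $|J(x)|\leq Cm(x_n+Ch)^{9/5}$. A second interpolation gives
$$
|\pa^\alpha J(x)|\leq Cm(x_n+Ch)^{3/2},\qquad|\alpha|\leq3.
$$
Since $\Theta(\tau)\leq\|g\|_{L^2}$, Proposition~\ref{prop:gauge} now yields,
with a larger $K$ and for all large $\tau$,
$$
\Theta(\tau)\leq C\tau^K\sup_te^{-\tau t}m(t)^{3/2}
=C\tau^K\,\Theta(2\tau/3)^{3/2}.
$$

Put $\Theta_1(\tau)=C_1\tau^{2K}\Theta(\tau)$. If $C_1\geq1$ is large enough,
the last inequality implies $\Theta_1(\tau)\leq\Theta_1(2\tau/3)^{3/2}$. By
\eqref{eq:decay} there is a large $\tau_0$ with
$\Theta_1(\tau_0)\leq e^{-1}$. For $\tau_j=(3/2)^j\tau_0$, induction gives
$\Theta(\tau_j)\leq\Theta_1(\tau_j)\leq e^{-\tau_j/\tau_0}$, that is,
$$
m(t)\leq e^{\tau_j(t-1/\tau_0)}.
$$
Letting $j\to\infty$, we find that $m(t)=0$ for $t<1/\tau_0$. Thus
$\tilde P=P$ near $p$, which proves (1).

For (2), let $P(p,\cdot)$ be admissible and satisfy \eqref{eq:general}, with
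$T_p\pa M=\{v_n=0\}$. By Proposition~\ref{prop:generic} and the discussion
after it, this excludes only a proper algebraic subset of $S_d$. Every
$\tilde F$ with the given boundary distances agrees with $F$ on $T_p\pa M$. By
Proposition~\ref{prop:shadow}, on $T_pM$ we have $\tilde F=F\circ L$, with $L$
the identity on $T_p\pa M$. In particular $\tilde F$ is admissible at $p$.

Divide these metrics into two groups, according to whether $L$ preserves or
interchanges the two sides of $T_p\pa M$. Within one group, any two norms at
$p$ are related by a linear map which fixes $T_p\pa M$ pointwise and preserves
its sides. Such a map is the differential of a local diffeomorphism of $M$
fixing the boundary. Part (1) then shows that each group consists of a single
class, and the theorem is proved.

\end{document}
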